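\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}

\title{Transportation cost spaces over graphs of large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the earthmover metric over any regular graph of degree at least three and girth $g$ has distortion $\Omega(g)$ in $L^1$. For fixed degree this is optimal. Graphs of large girth can themselves embed in $L^1$ with bounded distortion, so the obstruction appears only at the level of measures. The same bound holds for linear embeddings of the transportation cost space in $L^p$, $0<p<1$, and hence for sketches. For finite quotients of a non-amenable group, we obtain a bound linear in the injectivity radius. All these results follow from one inequality, valid for every finite graph, between the distortion and the cost of cutting the graph into pieces of about the cardinality of a ball.
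\end{abstract}

\maketitle

\section{Introduction}

Let $(V,d)$ be a finite metric space. Its \emph{transportation cost space}, or \emph{Lipschitz free space}, $\F(V)$ consists of the signed measures on $V$ of total mass zero, with the norm
\[
\|\mu\|=\sup\{\mu(f): f\colon V\to\R \text{ is $1$-Lipschitz}\},\qquad \mu(f)=\sum_{x\in V}\mu(x)f(x).
\]
The induced distance between probability measures is the \emph{earthmover}, or \emph{Wasserstein}, metric $W_1$. For $0<p\le 1$, we write $c_p(\F(V))$ for the infimum of the $D$ for which there is a linear map $T$ into an $L^p$-space with
\begin{equation}\label{eq:T}
\|\mu\|\le\|T\mu\|_p\le D\|\mu\|\qquad\text{for all }\mu\in\F(V).
\end{equation}
For $p=1$, this is also the least distortion of any embedding of the earthmover metric in $L^1$, linear or not (see \S\ref{ssec:linear}).

Determining when $\F(V)$ embeds in $L^1$ is a central problem on free spaces; see the introduction of \cite{Gartland}. The known lower bounds rely on special structure. Khot and Naor treat the Hamming cube by Fourier analysis \cite{KN}, and Naor and Schechtman treat the planar grid by a Sobolev inequality \cite{NS}. The criteria of Baudier--Gartland--Schlumprecht \cite{BGS} and Gartland--Ostrovskii \cite{GO} apply to graphs with suitable structure on many scales, such as diamond graphs. In this paper we give a lower bound that needs neither symmetry nor spectral information, and use it to determine the effect of girth.

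\subsection{Large girth}
Linial, Magen and Naor proved that a regular graph of degree at least three and girth $g$ has Euclidean distortion $\Omega(\sqrt g)$, and asked whether its $L^1$-distortion must also tend to infinity with $g$ \cite{LMN}. Ostrovskii showed that it need not \cite{Ostrovskii}, building on work of Arzhantseva--Guentner--\v Spakula \cite{AGS}. Our first result is that for the earthmover metric the answer is positive, with the best possible rate.

\begin{theorem}\label{thm:girth}
Let $\Gamma$ be a finite connected $k$-regular graph of girth $g$, with $k\ge3$. Then
\[
c_1(\F(\Gamma))\ge g/1536.
\]
For every $p\in(0,1)$ we also have $c_p(\F(\Gamma))\ge a_p\,g$, where $a_p>0$ depends only on $p$.
\end{theorem}

For each fixed $k$ the order $g$ is attained (Example~\ref{ex:sharp}). To our knowledge, no lower bound tending to infinity with $g$ was previously known for all such graphs. It is classical that approximating $\Gamma$ by random dominating trees costs $\Omega(g)$; see \cite{Bartal,RR}. Such an approximation gives an embedding of $\F(\Gamma)$ in $L^1$ \cite{Charikar}, so Theorem~\ref{thm:girth} extends that lower bound from trees to all embeddings.

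The case $p<1$ has an algorithmic meaning. A \emph{sketch} of a normed space $X$, of size $\sigma$ and approximation $D$, is a random map $X\to\{0,1\}^\sigma$ such that the images of $x$ and $y$ suffice to distinguish $\|x-y\|\le1$ from $\|x-y\|>D$ with probability at least $2/3$.

\begin{corollary}\label{cor:sketch}
For $\Gamma$ as in Theorem~\ref{thm:girth}, every sketch of $\F(\Gamma)$ of size $\sigma$ and approximation $D$ satisfies $\sigma D\ge cg$, where $c>0$ is an absolute constant.
\end{corollary}

\subsection{Local expansion}
For bounded degree, the absence of short cycles can be replaced by expansion inside balls. We write $\partial A$ for the set of edges with exactly one endpoint in $A$.

\begin{theorem}\label{thm:local}
Let $\Gamma$ be a finite connected graph with degrees at most $\Delta$, where $\Delta\ge2$. Let $0<\epsilon\le1$ and let $r\ge1$ be an integer. Suppose that $|\partial A|\ge\epsilon\Delta|A|$ for every set $A$ contained in a closed ball of radius $r$. Then
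\[
c_1(\F(\Gamma))\ge\frac{\epsilon^2r}{640\log\Delta},\qquad
c_p(\F(\Gamma))\ge a_p'\,\frac{\epsilon^3r}{\log\Delta}\quad(0<p<1),
\]
where $a_p'>0$ depends only on $p$.
\end{theorem}

Nothing is assumed about sets that are not contained in such a ball, so $\Gamma$ may be very far from an expander.

\begin{corollary}\label{cor:box}
Let $G$ be a non-amenable group with a fixed finite generating set, and let $0<p\le1$. There is $c>0$ such that $c_p(\F(G/H))\ge cr$ for every integer $r\ge1$ and every finite index normal subgroup $H$ containing no non-trivial element of length at most $2r+2$.
\end{corollary}

\subsection{A general lower bound}
Both theorems are obtained by estimating the following quantity, which measures the failure of hyperfiniteness.

\begin{definition}
Let $\Gamma=(V,E)$ be a finite graph with degrees at most $\Delta$. For $K\ge1$, let
\[
h_\Gamma(K)=\min\frac{|E'|}{\Delta|V|},
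\]
where the minimum is over all $E'\subset E$ such that every component of $(V,E\setminus E')$ has at most $K$ vertices.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\Gamma=(V,E)$ be a finite graph with degrees at most $\Delta$, and let $d$ be any metric on $V$ in which edges have length at most $1$. For $R>0$, put
\[
b(R)=\max_{x\in V}|\{y\in V:d(x,y)<R\}|,\qquad h=h_\Gamma(8b(R)).
\]
Then
\[
c_1(\F(V,d))\ge\frac{hR}{16},\qquad c_p(\F(V,d))\ge\kappa_p\,h^2R\quad(0<p<1),
\]
where $\kappa_p\in(0,1)$ depends only on $p$.
\end{theorem}

Thus an embedding of distortion $D$ in $L^1$ forces the graph to fall into pieces of at most $8b(R)$ vertices after the removal of at most $16D\Delta|V|/R$ edges.

\subsection{Methods and remarks}
We test an embedding on the difference $\mu$ of two independent random samples, each of density about $1/b(R)$. Most points of one sample are at distance at least $R$ from the other, so $\|\mu\|$ is about $R$ times the sample size.

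On the other hand, a set $A$ with $t\,b(R)$ points sees an imbalance $|\mu(A)|$ of order at most $\min(t,\sqrt t)$ on average. Small sets can be charged to their boundaries if small sets expand. Large sets need only a much weaker isoperimetric inequality, because of the square root. We show that if $h>0$, then some subgraph satisfies both inequalities at once.

For $p=1$, the coarea formula then concludes the proof. For $p<1$ it is not available. Instead, we control each order statistic of the gradient separately, by testing the embedding on random sums of edges.

Several ingredients have antecedents. Sparse test measures appear in \cite{KN}, in the form of uniform measures on cosets of a code. The reduction to a Sobolev inequality follows Kislyakov \cite{Kislyakov} and Naor--Schechtman \cite{NS}. Passing to a subgraph with a sublinear isoperimetric profile is an idea of Koml\'os and Szemer\'edi \cite{KS}. Lemma~\ref{lem:grow} is the usual ball growing argument, as in \cite{LR}.

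Theorem~\ref{thm:main} is a necessary condition only; we do not characterize the spaces whose earthmover metric embeds in $L^1$. For irregular graphs of minimum degree three, Theorem~\ref{thm:local} gives a bound linear in $g$, but with a constant that depends on the maximum degree. This leaves the following open.

\begin{question}
Does Theorem~\ref{thm:girth} hold for all finite connected graphs of minimum degree at least three?
\end{question}

\subsection*{Outline of the paper}
Section~\ref{sec:examples} contains examples and the passage from embeddings to families of functions. In Section~\ref{sec:sub} we extract the expanding subgraph. In Section~\ref{sec:construction} we construct the test measure and prove Theorem~\ref{thm:main} for $p=1$. The case $p<1$ is treated in Section~\ref{sec:Lp}. The remaining results are deduced in Section~\ref{sec:applications}.

\section{Examples and preliminary remarks}\label{sec:examples}

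Graphs are simple. Unless another metric is specified, they carry the path metric.

\subsection{Optimality and earlier cases}

\begin{example}\label{ex:sharp}
Every finite metric space with at least two points satisfies $c_1(\F(V))=O(\log|V|)$, by \cite{Charikar} and \cite{FRT}. The same bound holds for $c_p$, since $L^1$ embeds isometrically in $L^p$ for $p<1$. For fixed $k\ge3$, there are $k$-regular graphs of arbitrarily large girth $g$ with $\log|V|=O(g)$ \cite{ES}. Hence Theorem~\ref{thm:girth} is sharp up to a constant factor. Likewise, Corollary~\ref{cor:box} is sharp for any family of subgroups with $\log[G:H]=O(r)$.
\end{example}

\begin{example}
Let $\Gamma$ be the Hamming cube $\{0,1\}^m$ and let $R=m/4$. The entropy bound for binomial coefficients gives $8b(R)\le2^{0.9m}$ for large $m$. By the edge-isoperimetric inequality, a subgraph of the cube with $K$ vertices has average degree at most $\log_2K$. So $h\ge1/20$, and Theorem~\ref{thm:main} recovers the bound $c_1(\F(\Gamma))=\Omega(m)$ of \cite{KN}.
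\end{example}

\begin{remark}
If $\Gamma$ is a normal cover of $\Gamma'$, then the uniform measures on the fibres form an isometric copy of $\Gamma'$ in the earthmover metric of $\Gamma$. Such quotients are used in \cite{KN}, and they give lower bounds for normal covers of expanders. The point of Theorem~\ref{thm:girth} is that no such quotient is assumed.
\end{remark}

\subsection{Embeddings as families of functions}\label{ssec:linear}
The probability measures on $V$ contain a translate of an open subset of $\F(V)$. By weak$^*$ differentiation, a bi-Lipschitz embedding of such an open set in $L^1$ yields a linear embedding of $\F(V)$ in an $L^1$-space, with no larger distortion; see \cite[Chapter 7]{BL} and \cite{NS}. It is therefore enough to consider linear maps.

Let $T\colon\F(V)\to L^p(\Theta)$ satisfy \eqref{eq:T}. Fix $o\in V$ and put $f_\theta(x)=T(\delta_x-\delta_o)(\theta)$. By linearity, $(T\mu)(\theta)=\mu(f_\theta)$ almost everywhere, so
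\begin{equation}\label{eq:family}
\|\mu\|^p\le\int_\Theta|\mu(f_\theta)|^p\,d\theta\le D^p\|\mu\|^p\qquad\text{for all }\mu\in\F(V).
\end{equation}
All the probability spaces used below are finite, so expectations commute with this integral.

\section{Expanding subgraphs}\label{sec:sub}

In Sections~\ref{sec:sub}--\ref{sec:Lp} we keep the notation of Theorem~\ref{thm:main}, and we assume, as we may, that $h>0$. Put
\[
N=4b(R),\qquad\gamma=\frac h8,\qquad\omega(a)=\min\big(a,\,N^{1/8}a^{7/8}\big).
\]
Note that $\gamma<1$, and that $\omega$ is increasing. For $A\subset U\subset V$, let $\partial_UA$ be the set of edges joining $A$ to $U\setminus A$.

\begin{proposition}\label{prop:sub}
There is a set $U\subset V$, of cardinality $n>2N$, such that
\begin{equation}\label{eq:iso}
|\partial_UA|\ge\gamma\Delta\,\omega(|A|)\qquad\text{for all }A\subset U\text{ with }|A|\le n/2.
\end{equation}
\end{proposition}

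\begin{proof}
For $W\subset V$, let $\chi(W)$ be the least number of edges whose removal from the subgraph induced on $W$ leaves components with at most $2N$ vertices. Put
\[
\Psi(a)=h\Delta\,(a-\omega(a))\ge0.
\]
By the definition of $h$, we have $\chi(V)=h\Delta|V|>\Psi(|V|)$. Choose $U\subset V$ minimal under inclusion with $\chi(U)>\Psi(|U|)$, and let $n=|U|$. As $\chi(U)>0$, we have $n>2N$.

Let $A\subset U$ have cardinality $a$, with $0<a\le n/2$. By minimality,
\[
\Psi(n)<\chi(U)\le\chi(A)+\chi(U\setminus A)+|\partial_UA|\le\Psi(a)+\Psi(n-a)+|\partial_UA|.
\]
Therefore
\[
|\partial_UA|\ge h\Delta\big(\omega(a)+\omega(n-a)-\omega(n)\big).
\]
Now $n-a\ge\max(a,N)$, and $\omega'(t)=\frac78(N/t)^{1/8}$ for $t>N$. Hence
\[
\omega(n)-\omega(n-a)\le\frac78\,a\Big(\frac N{\max(a,N)}\Big)^{1/8}=\frac78\,\omega(a),
\]
and \eqref{eq:iso} follows.
\end{proof}

We fix such a set $U$. Let $E_U$ be the set of edges with both endpoints in $U$, and let $m=|E_U|$, so that $0<m\le\Delta n/2$. For a function $f$ and an edge $e=xy$, we write $|\nabla f|(e)=|f(x)-f(y)|$.

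\section{Construction}\label{sec:construction}

\subsection{The test measure}
Let $s=\lfloor n/N\rfloor$. Since $n>2N$,
\begin{equation}\label{eq:s}
s\le\frac nN\le\frac32\,s.
\end{equation}
Choose $x_1,\dots,x_s,y_1,\dots,y_s$ independently and uniformly in $U$, and set
\[
\mu=\sum_{i=1}^s(\delta_{x_i}-\delta_{y_i})\in\F(V).
\]

\begin{lemma}\label{lem:large}
For $0<p\le1$, we have $\E\|\mu\|^p\ge\frac34(Rs)^p$.
\end{lemma}

\begin{proof}
Let $Y=\{y_1,\dots,y_s\}$, and let $Z$ be the number of $i$ with $d(x_i,Y)\ge R$. Testing against the $1$-Lipschitz function $\min(R,d(\cdot,Y))$ gives $\|\mu\|\ge RZ$.

For each $i$, the probability that $d(x_i,Y)<R$ is at most $s\,b(R)/n\le1/4$. So $\E Z\ge3s/4$. As $0\le Z\le s$, we have $Z^p\ge s^{p-1}Z$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:small}
Let $0<p\le1$ and $t>0$. If $u\colon U\to[0,1]$ is non-zero at no more than $tN$ points, then
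\[
\E|\mu(u)|^p\le2\min(t,\,t^{p/2}).
\]
\end{lemma}

\begin{proof}
Each sample point lies in the support of $u$ with probability at most $tN/n\le t/s$. By subadditivity of $z\mapsto z^p$,
\[
\E|\mu(u)|^p\le\sum_{i=1}^s\big(\E u(x_i)^p+\E u(y_i)^p\big)\le2t.
\]
The variables $u(x_i)-u(y_i)$ are independent and centred, so $\E|\mu(u)|^2\le2s\,\E u(x_1)^2\le2t$. By Jensen's inequality, $\E|\mu(u)|^p\le(2t)^{p/2}\le2t^{p/2}$.
\end{proof}

\subsection{Embeddings in $L^1$}

\begin{proposition}\label{prop:sob1}
For every $f\colon U\to\R$,
\[
\E|\mu(f)|\le\frac2{\gamma\Delta N}\sum_{e\in E_U}|\nabla f|(e).
\]
\end{proposition}

\begin{proof}
Let $A\subset U$ be non-empty with $|A|\le n/2$, and put $t=|A|/N$. Lemma~\ref{lem:small} and \eqref{eq:iso} give
\[
\E|\mu(1_A)|\le2\min(t,t^{1/2})\le2\min(t,t^{7/8})=\frac{2\,\omega(|A|)}N\le\frac{2\,|\partial_UA|}{\gamma\Delta N}.
\]
Since $\mu$ has total mass zero, we may subtract a median from $f$. Then
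\[
f=\int_0^\infty\big(1_{\{f>\tau\}}-1_{\{f<-\tau\}}\big)\,d\tau,
\]
and all these level sets have at most $n/2$ points. Apply the previous inequality to each of them, and use the coarea formula
\[
\int_0^\infty\big(|\partial_U\{f>\tau\}|+|\partial_U\{f<-\tau\}|\big)\,d\tau=\sum_{e\in E_U}|\nabla f|(e).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $p=1$]
Let $(f_\theta)$ satisfy \eqref{eq:family} with $p=1$. Edges have length at most $1$, so $\int|\nabla f_\theta|(e)\,d\theta\le D$ for every edge $e$. By Lemma~\ref{lem:large}, Proposition~\ref{prop:sob1} and \eqref{eq:s},
\[
\frac34Rs\le\E\|\mu\|\le\int_\Theta\E|\mu(f_\theta)|\,d\theta\le\frac{2Dm}{\gamma\Delta N}\le\frac{Dn}{\gamma N}\le\frac{3Ds}{2\gamma}.
\]
Thus $D\ge\gamma R/2=hR/16$.
\end{proof}

\section{Gradient estimates in $L^p$}\label{sec:Lp}

Let $0<p<1$, and let $(f_\theta)$ satisfy \eqref{eq:family}. For $f\colon U\to\R$ and a real number $j>0$, let $\lambda_f(j)$ be the $\lceil j\rceil$-th largest of the $m$ numbers $|\nabla f|(e)$, $e\in E_U$. If $j>m$, set $\lambda_f(j)=0$. In both cases, fewer than $j$ edges of $E_U$ have $|\nabla f|(e)>\lambda_f(j)$.

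\subsection{Order statistics of the gradient}

\begin{lemma}\label{lem:order}
For every $j>0$,
\[
\int_\Theta\lambda_{f_\theta}(j)^p\,d\theta\le4\Big(\frac{D\Delta n}j\Big)^p.
\]
\end{lemma}

\begin{proof}
We may assume that $j\le m$. Let $q=\lceil m/j\rceil$, so that $q\le2m/j\le\Delta n/j$. Choose $q$ edges $v_iw_i$ independently and uniformly in $E_U$, and independent uniform signs $\varepsilon_i$. Put
\[
\nu=\sum_{i=1}^q\varepsilon_i(\delta_{v_i}-\delta_{w_i}),
\]
so that $\|\nu\|\le q$.

Fix $f$. At least $j$ edges have gradient at least $\lambda_f(j)$. One of them is chosen with probability at least $1-(1-j/m)^q\ge1/2$. Suppose that this happens for the index $i$, and condition on the edges and on all the other signs. For at least one of the two values of $\varepsilon_i$, we have $|\nu(f)|\ge\lambda_f(j)$. Hence
\[
\E|\nu(f)|^p\ge\tfrac14\,\lambda_f(j)^p.
\]
Take $f=f_\theta$, integrate over $\Theta$, and use the upper bound in \eqref{eq:family}.
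\end{proof}

\subsection{From the gradient to the function}
For an integer $a\ge1$, define
\[
j_a=\frac{\gamma\Delta\,\omega(a)}2,\qquad
\ell_a=\Big\lceil\frac{2a}{\gamma\,\omega(a)}\Big\rceil\le\frac{3a}{\gamma\,\omega(a)},\qquad
M_a(f)=\ell_a\,\lambda_f(j_a).
\]
For $u\colon U\to[0,\infty)$, let $u^*(a)$ be the $a$-th largest value of $u$, counted with multiplicity. Set $u^*(a)=0$ if $a>n$.

\begin{lemma}\label{lem:step}
Suppose that $0$ is a median of $f\colon U\to\R$, and let $u$ be the positive or the negative part of $f$. Then
\[
u^*(a)-u^*(2a)\le M_a(f)\qquad\text{for all }a\ge1.
\]
\end{lemma}

\begin{proof}
Let $\lambda=\lambda_f(j_a)$. If $u^*(a)\le\ell_a\lambda$, there is nothing to prove. Otherwise, consider the increasing sets
\[
A_i=\{u\ge u^*(a)-i\lambda\},\qquad0\le i\le\ell_a.
\]
They lie in the support of $u$, so $a\le|A_i|\le n/2$. By \eqref{eq:iso}, each has at least $2j_a$ boundary edges in $U$.

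As $|\nabla u|\le|\nabla f|$, at least $j_a$ of the boundary edges of $A_i$ satisfy $|\nabla u|\le\lambda$. For $i<\ell_a$, their outer endpoints lie in $A_{i+1}\setminus A_i$. Each vertex has degree at most $\Delta$, so
\[
|A_{i+1}|\ge|A_i|+j_a/\Delta.
\]
It follows that $|A_{\ell_a}|\ge a+\ell_aj_a/\Delta\ge2a$. This means that $u^*(2a)\ge u^*(a)-\ell_a\lambda$.
\end{proof}

\begin{proposition}\label{prop:sobp}
For every $f\colon U\to\R$,
\[
\E|\mu(f)|^p\le8\sum_{a\in\{1,2,4,\dots\}}M_a(f)^p\,\min\Big(\frac aN,\Big(\frac aN\Big)^{p/2}\Big).
\]
\end{proposition}

\begin{proof}
Subtract a median from $f$, and let $u$ be its positive or negative part. Then $u$ is the finite sum, over the powers $a$ of $2$, of the functions
\[
u_a=\min(u,u^*(a))-\min(u,u^*(2a)).
\]
By Lemma~\ref{lem:step}, $u_a$ takes values in $[0,M_a(f)]$. It vanishes outside $\{u>u^*(2a)\}$, which has fewer than $2a$ points. Lemma~\ref{lem:small}, with $t=2a/N$, gives
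\[
\E|\mu(u_a)|^p\le4M_a(f)^p\min\big(a/N,(a/N)^{p/2}\big).
\]
Now sum over $a$ and over the two parts of $f$, using the subadditivity of $z\mapsto z^p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $p<1$]
Write $t=a/N$. By Lemma~\ref{lem:order},
\[
\int_\Theta M_a(f_\theta)^p\,d\theta\le4\Big(\frac{6Dn\,a}{\gamma^2\omega(a)^2}\Big)^p
=4\Big(\frac{6Dn}{\gamma^2N}\Big)^p\cdot
\begin{cases}t^{-p}&\text{if }t\le1,\\ t^{-3p/4}&\text{if }t\ge1.\end{cases}
\]
After multiplication by $\min(t,t^{p/2})$, the last factor becomes $t^{1-p}$ for $t\le1$, and $t^{-p/4}$ for $t\ge1$. As $a$ runs over the powers of $2$, these terms have sum at most
\[
S_p=\frac1{1-2^{p-1}}+\frac1{1-2^{-p/4}}.
\]
Lemma~\ref{lem:large}, Proposition~\ref{prop:sobp} and \eqref{eq:s} now give
\[
\frac34(Rs)^p\le\int_\Theta\E|\mu(f_\theta)|^p\,d\theta\le32\,S_p\Big(\frac{9Ds}{\gamma^2}\Big)^p.
\]
Since $\gamma=h/8$, we conclude that $D\ge\kappa_ph^2R$, with $\kappa_p=\frac1{576}(43S_p)^{-1/p}$.
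\end{proof}

\section{Large girth and local expansion}\label{sec:applications}

\subsection{Regular graphs of large girth}
We use the Moore bound for irregular graphs, in the following form.

\begin{theorem}[Alon--Hoory--Linial \cite{AHL}]\label{thm:moore}
A finite graph of average degree $\bar k\ge2$ and girth at least $2r+1$ has at least $(\bar k-1)^r$ vertices.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:girth}]
Distortions are at least $1$, so we may assume that $g\ge40$. Let
\[
r=\lfloor(g-1)/2\rfloor,\qquad R=\lfloor r/2\rfloor-4\ge g/4-5\ge g/8.
\]
Since $k\ge3$, we have $b(R)\le3(k-1)^{R-1}$. Hence
\[
8b(R)\le(k-1)^{R+4}\le(k-1)^{r/2}.
\]
By Theorem~\ref{thm:moore}, every subgraph of $\Gamma$ with at most $8b(R)$ vertices has average degree at most
\[
1+\sqrt{k-1}\le5k/6.
\]
To leave only components of this size, one must therefore remove at least a sixth of the $k|V|/2$ edges. So $h\ge1/12$, with $\Delta=k$. Theorem~\ref{thm:main} gives
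\[
c_1(\F(\Gamma))\ge\frac R{192}\ge\frac g{1536},\qquad
c_p(\F(\Gamma))\ge\frac{\kappa_pR}{144}\ge\frac{\kappa_p\,g}{1152}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sketch}]
Andoni, Krauthgamer and Razenshteyn proved the following \cite{AKR}. If a finite-dimensional normed space has a sketch of size $\sigma$ and approximation $D$, then for $0<\eta<1/3$ it embeds linearly in $\ell^{1-\eta}$ with distortion $O(\sigma D/\eta)$. Take $\eta=1/4$, and apply Theorem~\ref{thm:girth} with $p=3/4$.
\end{proof}

\subsection{Locally expanding graphs}

\begin{lemma}\label{lem:grow}
Under the hypotheses of Theorem~\ref{thm:local}, every set $W$ with at most $(1+\epsilon/4)^r$ vertices satisfies $|\partial W|\ge\epsilon\Delta|W|/2$.
\end{lemma}

\begin{proof}
We use induction on $|W|$, the empty set being trivial. Pick $x\in W$, and let $W_i$ be the set of points of $W$ at distance at most $i$ from $x$. The bound on $|W|$ gives some $i<r$ with $|W_{i+1}|\le(1+\epsilon/4)|W_i|$.

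Every edge from $W_i$ to $W\setminus W_i$ ends in $W_{i+1}\setminus W_i$. So there are at most $\epsilon\Delta|W_i|/4$ such edges. Therefore
\[
|\partial W|\ge|\partial W_i|+|\partial(W\setminus W_i)|-\frac{\epsilon\Delta|W_i|}2
\ge\frac{\epsilon\Delta|W_i|}2+|\partial(W\setminus W_i)|,
\]
and we apply the induction hypothesis to $W\setminus W_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $L=\epsilon r/(5\log\Delta)$. If $L<8$, the claimed bounds are at most $1$, provided that $a_p'\le1/40$. So assume that $L\ge8$, and take $R=\lfloor L\rfloor-3\ge L/2$. Since $\log(1+\epsilon/4)\ge\epsilon/5$,
\[
8b(R)\le\Delta^{R+3}\le\Delta^L\le(1+\epsilon/4)^r.
\]
Suppose that removing $E'$ leaves components with at most $8b(R)$ vertices. Every boundary edge of a component lies in $E'$, and belongs to the boundaries of exactly two components. Lemma~\ref{lem:grow} gives $|E'|\ge\epsilon\Delta|V|/4$, so $h\ge\epsilon/4$. By Theorem~\ref{thm:main},
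\[
c_1(\F(\Gamma))\ge\frac{\epsilon L}{128}=\frac{\epsilon^2r}{640\log\Delta},\qquad
c_p(\F(\Gamma))\ge\frac{\kappa_p\,\epsilon^2L}{32}=\frac{\kappa_p\,\epsilon^3r}{160\log\Delta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:box}]
Let $\Delta$ be the degree of the Cayley graph of $G$. By non-amenability, there is $\epsilon\in(0,1]$ such that $|\partial A|\ge\epsilon\Delta|A|$ for all finite $A\subset G$.

The quotient map $G\to G/H$ is injective on balls of radius $r+1$. So any set contained in a ball of radius $r$ in the Cayley graph of $G/H$ lifts to a subset of $G$ with the same number of vertices and of boundary edges. Theorem~\ref{thm:local} therefore applies to $G/H$, with $\epsilon$ and $\Delta$ independent of $H$.
\end{proof}

\end{document}
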